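\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\cg}{cov.gon}
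\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Rationally connected covers of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $m\geq 3$ and $n\geq 1$ we construct a smooth, rationally connected complex $m$-fold none of whose rationally connected branched covers of degree at most $n$ is ruled. In particular, in no dimension $m\geq 3$ do all rationally connected varieties have unirational parametrizations of bounded degree. The obstruction is a parity condition satisfied by every rationally connected cover of small degree. It is not detected by decompositions of the diagonal.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\Cb$. A \emph{cover of degree $n$} of a variety $X$ is a dominant, generically $n$-to-$1$ rational map
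\[
Y\dashrightarrow X
\]
from an irreducible variety $Y$. It is a \emph{unirational parametrization} if $Y$ is rational. A variety is \emph{ruled} if it is birational to a product $Y_0\times\Pb^1$.

\begin{example}[{\bf Curves and surfaces}]
A rationally connected variety of dimension at most $2$ is rational, by Castelnuovo's criterion. It therefore has a unirational parametrization of degree $1$.
\end{example}

Degree $1$ is not enough in dimension $3$. A smooth cubic threefold has a parametrization of degree $2$, but it is not rational \cite{CG}. It is a long-standing question whether every rationally connected variety has a parametrization of some degree. Conic bundles with large discriminant are expected to have none; see \cite[\S14]{Pr} and \cite{DJR}.\footnote{The preprint \cite{Ma} claims that rationally connected varieties are unirational. Nothing below depends on whether this is so.} For these there is a classical construction.

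\begin{example}[{\bf Enriques' construction}]\label{ex:enriques}
Let $X\to W$ be a conic bundle, and let $Y_0\subset X$ be an irreducible multisection of degree $n$. The conic acquires a point over $\Cb(Y_0)$, so $X$ has a cover of degree $n$ by $Y_0\times\Pb^1$. This cover is rational if $Y_0$ is rational, and it is rationally connected if $Y_0$ is.
\end{example}

Every conic bundle has a bisection, and hence a ruled double cover. The difficulty is to make the cover ruled while keeping it rationally connected. This leads to the following bounded-degree form of the unirationality question.

\begin{problem}[{\bf Unirationality in bounded degree}]\label{problem:main}
Fix $m\geq 3$. Is there an integer $n$ such that every rationally connected $m$-fold has a rational cover of degree at most $n$? Failing this, does every such variety have a cover of degree at most $n$ that is both ruled and rationally connected?
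\end{problem}

\para{Results}
We answer both questions in the negative, for every $m\geq 3$. We do this by finding a constraint on all rationally connected covers of small degree.

\begin{theorem}[{\bf Main Theorem}]\label{t:main}
For each $n\geq 1$ there is a tower of smooth, projective, rationally connected varieties
\[
\cdots\to X_4\to X_3\to X_2=\Pb^2,
\]
in which the generic fiber of each map is a conic, with the following property. Let $m\geq 3$, and let $Y$ be a rationally connected cover of $X_m$ of degree at most $n$. Let $L$ be the algebraic closure of $\Cb(\Pb^2)$ in $\Cb(Y)$. Then
\[
[\,\Cb(Y):L\cdot\Cb(X_m)\,]\quad\text{is odd.}
\]
\end{theorem}

In other words, all factors of $2$ in the degree of the cover come from a cover of the plane. A ruled variety has too many double covers for this to be possible.

\begin{corollary}[{\bf Applications}]\label{cor:main}
Let $m\geq 3$ and $n\geq 1$. There is a smooth, projective, rationally connected $m$-fold $X$, with a conic bundle structure $X\to W$, such that:
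\begin{enumerate}
\item\label{i:ruled} no rationally connected cover of $X$ of degree at most $n$ is ruled;
\item\label{i:uni} there is no dominant rational map $\Pb^m\dashrightarrow X$ of degree at most $n$;
\item\label{i:multi} $X\to W$ has no rationally connected multisection of degree at most $n$.
\end{enumerate}
\end{corollary}

\begin{remarks}\mbox{}
\begin{enumerate}
\item The variety $X$ depends on $n$. We do not produce a rationally connected variety that is not unirational, and we do not know whether our examples are unirational.
\item One cannot raise the dimension by taking products, since $X\times\Pb^1$ is itself ruled. The parity condition of Theorem~\ref{t:main} is what passes from one dimension to the next.
\item The first step of the tower is explicit and defined over $\mathbb{Q}$; see \eqref{e:conic}.
\end{enumerate}
\end{remarks}

\begin{remark}[{\bf Earlier work}]
The usual lower bounds for the degree of a parametrization are divisibility statements. Koll\'ar \cite{Ko1} showed that ruled covers of certain Fano hypersurfaces have degree divisible by a given prime. The degree of a unirational parametrization is also divisible by the \emph{torsion order}, the least positive multiple of the diagonal that has a Chow-theoretic decomposition. This invariant is known to be large for many Fano hypersurfaces of large dimension \cite{CL,Sch,LS}. Neither method gives Corollary~\ref{cor:main}. Indeed, $X_m$ has a ruled double cover, and using a bisection at each step shows that its torsion order divides $2^{m-2}$, whatever the value of $n$.

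Closer to our results are two theorems on special kinds of covers. Pukhlikov \cite{Pu} proved that a general Fano hypersurface of index $1$ and dimension at least $5$ has no nontrivial rationally connected Galois cover with abelian group. Diller, Ji and Riedl \cite{DJR} proved that a standard conic bundle over $\Pb^2$ with very general discriminant of degree at least $18$ has no rational multisection of degree $2$. Our varieties are special rather than general, but the bound on the degree is arbitrary and the monodromy is unrestricted.
\end{remark}

The proof of Theorem~\ref{t:main} has two ingredients, both of which rest on the Hodge index theorem. In Section~\ref{s:hilbert} we prove a uniform irreducibility theorem for families of covers of a fixed curve. It implies that a rational cover of $\Pb^2$ of bounded degree cannot kill all the residues of a suitable conic. In Section~\ref{s:conic} we show that a single surviving residue, along a divisor of large covering gonality, forces a rationally connected cover to have odd degree over the conic. In Section~\ref{s:proofs} we build the tower by induction, using the fact that extensions of odd degree do not kill residues.

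\section{Covers of a fixed curve}\label{s:hilbert}

Let $T$ be a smooth projective curve and let $k=\Cb(T)$. Let $C$ be a smooth, projective, geometrically connected curve of genus $g\geq 2$ over $k$. Write $\pi\colon\cC\to T$ for its minimal regular model and $\omega$ for the relative dualizing sheaf. Set $\Eb(C)=\pi_*\omega$, a vector bundle of rank $g$, and let $\mu(C)$ be the largest slope of a nonzero subsheaf of $\Eb(C)$.

We use the following standard facts \cite[III.11, III.18]{BHPV}. The class $\omega$ is nef, the numbers $\chi_a=\chi_{\rm top}(\cC_a)+2g-2$ are nonnegative, and
\begin{equation}\label{e:noether}
\omega^2+\sum_{a\in T}\chi_a=12\deg\Eb(C)\leq 12g\,\mu(C).
\end{equation}
If $C$ covers a curve $C'$ of genus at least $2$, then $\Eb(C')\subset\Eb(C)$, so $\mu(C')\leq\mu(C)$. If $k'/k$ is finite, then $\Eb(C_{k'})$ embeds in the pullback of $\Eb(C)$ \cite[Lemma 3.2]{Vi}. Pullback preserves semistability in characteristic $0$, so
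\begin{equation}\label{e:base}
\mu(C_{k'})\leq [k':k]\,\mu(C).
\end{equation}

Now fix a smooth projective complex curve $F$ of genus $\gamma\geq 2$, and suppose that $\phi\colon C\to F_k$ is a finite map of degree at most $n$. Let
\[
H(C)=\ker\bigl(H^1(F,\Zb/2)\to H^1(C_{\bar k},\Zb/2)\bigr).
\]
Then $|H(C)|\leq n$, because $C_{\bar k}$ dominates the corresponding abelian cover of $F$. Let $\cN$ be the normalization of $F\times T$ in $k(C)$. It is finite and flat over $F\times T$. For $a\in T$ write $F_a=F\times\{a\}$.

\begin{definition}
A point $a\in T$ is \emph{unramified} if $F_a$ is not in the branch locus of $\cN\to F\times T$. It is \emph{good} if it is unramified, the fiber $\cN_a$ is irreducible, and every class in $H^1(F,\Zb/2)$ that vanishes on the normalization of $\cN_a$ lies in $H(C)$.
\end{definition}

\begin{theorem}[{\bf Uniform irreducibility}]\label{t:hilbert}
There is a constant $c_1(n,\gamma)$ such that at most $c_1(n,\gamma)\,\mu(C)$ points of $T$ are not good.
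\end{theorem}

It is essential that $c_1$ does not depend on $g$. We will apply the Hodge index theorem to ramification curves on a fiber product, a device used by Kulikov \cite{Ku} in his work on Chisini's conjecture.

On normal surfaces we use Mumford's intersection pairing \cite[II(b)]{Mu}. It satisfies the projection formula, and distinct curves have nonnegative local intersection numbers. Pushing forward along a birational morphism does not decrease self-intersection. By the Hodge index theorem, a divisor of degree $0$ on the fibers of a map to a curve has nonpositive square.

Since $F$ is not rational, $\phi$ extends to a morphism $\cC\to F\times T$, which factors through $\cN$. Let $R\geq 0$ be its ramification divisor. Then $\omega=\phi^*K_F+R$, where both $\omega$ and $\phi^*K_F$ are nef. Hence
\begin{equation}\label{e:R}
\omega\cdot R\leq\omega^2.
\end{equation}
Write $g(\Theta)$ for the geometric genus of an irreducible curve $\Theta$, and set
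\[
\delta_a=g-1-\sum_{\Theta\subset\cN_a}\bigl(g(\Theta)-1\bigr).
\]
If $a$ is unramified, then $\cN_a$ is reduced, and $\delta_a$ is the sum of the delta invariants of its singular points.

\begin{lemma}\label{l:defect}
For every finite set $\Sigma\subset T$ we have $\sum_{a\in\Sigma}\delta_a\leq 12g\,\mu(C)$.
\end{lemma}

\begin{proof}
Suppose that $\cC_a$ has $s$ irreducible components $\Theta$. Its first Betti number is $2\sum g(\Theta)+\lambda$, where $\lambda\geq 0$ and $\sum g(\Theta)+\lambda\leq g$. Therefore
\[
\chi_a=2g-1+s-2\sum g(\Theta)-\lambda\geq g-1-\sum_{\Theta\subset\cC_a}\bigl(g(\Theta)-1\bigr).
\]
A component $\Theta$ that is contracted in $\cN$ lies in $R$. It satisfies $g(\Theta)-1\leq\omega\cdot\Theta$, by adjunction and the nefness of $\omega$. Summing gives $\sum_{a\in\Sigma}\delta_a\leq\sum_a\chi_a+\omega\cdot R$. Now apply \eqref{e:R} and \eqref{e:noether}.
\end{proof}

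Next, let $O$ be an irreducible component, other than the diagonal, of the normalization of $C\times_{F_k}C$. Let $p_1,p_2\colon O\to C$ be the projections, and let $e=\deg p_1<n$. Let $D$ be the reduced divisor of points of $O$ that lie over the diagonal, and set
\[
Z=eD-p_1^*p_{1*}D.
\]
This divisor has degree $0$. Let $\cY$ be the normalization of $F\times T$ in $k(O)$. The $p_i$ extend to finite maps $\cY\to\cN$. We denote a divisor on a generic fiber and its closure in a model by the same letter.

If $P$ is a geometric point of $C$ with ramification index $r_P$, then $C\times_{F_k}C$ has $r_P$ smooth branches at $(P,P)$, indexed by the $r_P$-th roots of unity. All but one of them are off the diagonal. In particular,
\begin{equation}\label{e:D}
p_{1*}D\leq\sum_P(r_P-1)P,
\end{equation}
and equality holds after summing the left side over all $O$.

\begin{lemma}\label{l:square}
On $\cY$ we have $Z^2\geq-12n^3g\,\mu(C)$.
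\end{lemma}

\begin{proof}
A base change of degree $\nu$ multiplies $Z^2$ by $\nu$. By \eqref{e:base} we may therefore assume that all points of $D$ and all ramification points of $\phi$ are $k$-rational. The curve $O$ may become disconnected, which does no harm.

Let $\cY_1$ be the normalization of $\cC$ in $O$, taken via $p_1$. It maps birationally to $\cY$. By \eqref{e:noether} it suffices to prove that, on $\cY_1$,
\begin{equation}\label{e:Z}
Z^2=e^2D^2-e\,(p_{1*}D)^2\geq-n^3\omega^2.
\end{equation}

Each ramification point $P$ is now a section of $\cC$, with $P^2=-\omega\cdot P\leq 0$. Put $j_P=P\cdot(R-(r_P-1)P)$. Since $R\cdot P\leq\omega\cdot P$, we have $j_P\leq n\,\omega\cdot P$. Also $\sum(r_P-1)\,\omega\cdot P\leq\omega^2$ by \eqref{e:R}. Expanding the square and using \eqref{e:D}, we get
\begin{equation}\label{e:push}
(p_{1*}D)^2\leq\sum_P(r_P-1)j_P\leq n\,\omega^2.
\end{equation}

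Let $\widetilde P$ be a point of $D$ over $P$. We claim that $\widetilde P^2\geq P^2-j_P$ on $\cY_1$. At a closed point of the section $P$, choose formal coordinates $t,u$, where $t$ comes from $T$ and $P=\{u=0\}$. Write $r=r_P$. A local coordinate on $F$ pulls back to a series
\[
z=b_0(t)+b_r(t)u^r+b_{r+1}(t)u^{r+1}+\cdots,
\]
and the point contributes $j=\ord_t b_r$ to $j_P$. Blow up the point of $P$ in this fiber $j$ times, so that $u=t^jv$. Then
\[
z-b_0=b_rt^{jr}v^r\Bigl(1+\sum_{i\geq 1}\frac{b_{r+i}t^{ji}}{b_r}v^i\Bigr)=b_rt^{jr}w^r,
\]
where $t,w$ are formal coordinates on the blowup. For each $r$-th root of unity $\zeta$, the automorphism $w\mapsto\zeta w$ commutes with the map to $F\times T$.

Make these blowups at every point of $P$. Call the resulting surface $\cC^+$, and let $\cY^+$ be its normalization in $O$. Take the root $\zeta$ that indexes the branch $\widetilde P$. By normality, the pair $(\mathrm{id},\zeta)$ lifts $\Spec\Cb[[t,w]]\to\cC^+$ to $\cY^+$, and the lift carries $\{w=0\}$ into $\widetilde P$. The corresponding completed local ring of $\cY^+$ is a domain, is finite over $\Cb[[t,w]]$, and retracts onto it. The two rings are therefore equal. So $\cY^+\to\cC^+$ is \'etale along $\widetilde P$, and $\widetilde P^2=P^2-j_P$ on $\cY^+$. Pushing forward to $\cY_1$ proves the claim.

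It follows that $D^2\geq\sum\widetilde P^2\geq-(n+1)\omega^2$. Together with \eqref{e:push} and $e\leq n-1$, this gives \eqref{e:Z}.
\end{proof}

Let $C'$ be the curve whose function field is $\{h\in k(C):p_1^*h=p_2^*h\}$. Then $\phi$ factors as $C\to C'\to F_k$, and $C\to C'$ has degree greater than $1$. The next lemma finds a vertical divisor in each fiber where $C$ behaves worse than $C'$.

\begin{lemma}\label{l:vertical}
Suppose that $a$ is unramified for $C$ and good for $C'$, but not good for $C$. Then there is a divisor $A$ supported on $\cY_a$ such that
\[
-A^2\leq n^4(n+1)\delta_a\qquad\text{and}\qquad Z\cdot A\leq n^4(n+1)\delta_a-\frac{\deg D}{n}.
\]
\end{lemma}

\begin{proof}
Let $\Xi\subset F_a$ be the image of the singular locus of $\cN_a$, and let $B\subset F\times T$ be the reduced branch divisor of $\cN$. Suppose that the delta invariants over a point $z\in\Xi$ add up to $\delta\geq 1$. The discriminant of $\cN_a\to F_a$ then vanishes at $z$ to order at most $2\delta+n-1\leq(n+1)\delta$. It is the restriction of the discriminant of $\cN\to F\times T$, so
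\begin{equation}\label{e:B}
\sum_{z\in\Xi}(B\cdot F_a)_z\leq(n+1)\delta_a.
\end{equation}
The map $\sigma\colon\cY\to F\times T$ has degree at most $n^2$ and is branched only along $B$. Hence $\cY_a$ is reduced. Moreover, both $\sigma_*D$ and the discriminant divisor of $\sigma$ are at most $n^2B$.

Call the closure of a connected component of $\cY_a\setminus\sigma^{-1}(\Xi)$ a \emph{piece}. Each $p_i$ maps each piece onto a single irreducible component of $\cN_a$. Choose a component $\Theta$ of $\cN_a$ with $p_{1*}D\cdot\Theta\geq(\deg D)/n$.

We claim that some piece $A$ with $p_1(A)=\Theta$ meets $D$ only over $\Xi$. Suppose not. Then each such piece contains a point $y\notin\sigma^{-1}(\Xi)$ with $p_1(y)=p_2(y)$, and so $p_2$ also maps it onto $\Theta$.

Let $\Omega$ be the fiber of $\cN$ over a general point of $F_a$. The fiber of $\cY$ over this point is the edge set of a directed graph on $\Omega$. The monodromy group of $\cN\to F\times T$ acts on this finite graph, transitively on vertices, so its connected components are strongly connected. By Galois theory, they are the fibers of the map from $\cN$ to the analogous model $\cN'$ of $C'$.

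Every edge that starts in $\Theta$ ends in $\Theta$, so $\Omega\cap\Theta$ is a union of such fibers. Since $\cN'_a$ is irreducible, $\Theta$ surjects onto it. Thus $\Theta=\cN_a$.

Now let $\widetilde F\to F$ be an \'etale double cover whose class vanishes on the normalization of $\Theta$. Away from $\Xi$, the map $\Theta\to F$ has a lift $\lambda$ to $\widetilde F$. On each connected component of $\cY_a\setminus\sigma^{-1}(\Xi)$, the lifts $\lambda p_1$ and $\lambda p_2$ agree at one point, and hence everywhere. So $\lambda$ is constant on the general fibers of $\cN_a\to\cN'_a$, and the class of $\widetilde F$ lies in $H(C')\subset H(C)$. We have shown that $a$ is good for $C$. This contradiction proves the claim.

Take $A$ as in the claim. The projection formula and \eqref{e:B} give $D\cdot A\leq n^2(n+1)\delta_a$. Since $p_{1*}A$ is a positive multiple of $\Theta$,
\[
Z\cdot A=e\,D\cdot A-p_{1*}D\cdot p_{1*}A\leq n^3(n+1)\delta_a-\frac{\deg D}{n}.
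\]

Finally, $-A^2=A\cdot(\cY_a-A)$, and these two curves meet only over $\Xi$. Let $z\in\Xi$, and let $\theta$ be a local equation at $z$ for the discriminant of $\cY_a\to F_a$. The discriminant lies in the conductor of $\cO_{\cY_a}$. Hence there is a regular function on a neighborhood of $\sigma^{-1}(z)$ in $\cY$ that restricts to $\theta$ on $A$ and to $0$ on $\cY_a-A$. The points over $z$ therefore contribute at most $n^2\ord_z\theta\leq n^4(B\cdot F_a)_z$ to $A\cdot(\cY_a-A)$. The bound on $-A^2$ follows from \eqref{e:B}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hilbert}]
Write $\mu=\mu(C)$. All implied constants depend only on $n$ and $\gamma$.

We first show, by induction on $\deg\phi$, that all but $O(\mu)$ unramified points are good. Suppose that $\phi$ is \'etale. By purity, $\cN\to F\times T$ is \'etale over the set of unramified points. The fibers over that set are smooth and connected, and the kernel of the pullback on $H^1(F,\Zb/2)$ is constant. So every unramified point is good.

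Otherwise the ramification divisor of $\phi$ has degree $r\geq 1$, and $g\leq n\gamma r$ by Riemann--Hurwitz. By the statement following \eqref{e:D}, we can choose $O$ with
\[
\deg D\geq\frac rn\geq\frac{g}{n^2\gamma}.
\]
Points that are unramified for $C$ are unramified for $C'$. By induction, all but $O(\mu)$ of them are good for $C'$. Put $\beta=1/(2n^3\gamma)$. By Lemma~\ref{l:defect}, all but $O(\mu)$ points satisfy $n^4(n+1)\delta_a\leq\beta g$.

Let $\Sigma$ be a finite set of unramified points that have both of these properties and are not good for $C$. For $a\in\Sigma$, Lemma~\ref{l:vertical} gives a divisor $A_a$ with $A_a^2\geq-\beta g$ and $Z\cdot A_a\leq-\beta g$. By the Hodge index theorem and Lemma~\ref{l:square},
\[
0\geq\Bigl(Z-\sum_{a\in\Sigma}A_a\Bigr)^2\geq-12n^3g\mu+|\Sigma|\,\beta g.
\]
The genus cancels, and $|\Sigma|=O(\mu)$. This completes the induction.

It remains to count the ramified points. Choose a cover $T'\to T$ of degree $n!$ that is totally ramified over each of them. By Abhyankar's lemma, their preimages are unramified for the base change of $C$. By the first part and \eqref{e:base}, all but $O(\mu)$ of these preimages are good.

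Suppose that $a$ is ramified and that its preimage is good. Then $\cN_a$ has a single component $\Theta$, of multiplicity at least $2$. On $\cC$ this gives $2g-2\geq 2\,\omega\cdot\Theta\geq 4(g(\Theta)-1)$, so $\delta_a\geq(g-1)/2\geq g/4$. By Lemma~\ref{l:defect} there are at most $48\mu$ such points.
\end{proof}

\section{Rational curves on covers of conic bundles}\label{s:conic}

Let $L$ be a function field over $\Cb$, and let $Q$ be the conic $u^2-av^2=b$ over $L$. At a divisorial valuation $w$ of $L$ with residue field $\kappa$, the \emph{residue} of $Q$ is the class of $a^{w(b)}/b^{w(a)}$ in $\kappa^\times/\kappa^{\times 2}$. It depends only on the class $[Q]\in\Br(L)$. At an extension of $w$ with ramification index $r$, the residue is the $r$-th power of the image of the residue at $w$.

In an extension of $L$ of odd degree, some extension of $w$ has odd ramification index and odd residue degree. So a nonzero residue survives at some extension of $w$.

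The \emph{covering gonality} $\cg(\Delta)$ of a variety $\Delta$ is the least gonality of a family of irreducible curves that covers $\Delta$ \cite{BDELU}. It is a birational invariant. If $\Delta'$ is a cover of $\Delta$ of degree $N$, then
\[
\cg(\Delta)\leq\cg(\Delta')\leq N\cg(\Delta).
\]

We need two results from the minimal model program. First, a $\mathbb{Q}$-factorial projective klt pair whose log canonical class is not pseudoeffective has a minimal model program that ends in a Mori fiber space \cite[Corollary 1.3.3]{BCHM}. Second, $\frac12$-log canonical Fano varieties of a given dimension form a bounded family \cite[Theorem 1.1]{Bi}.

\begin{lemma}\label{l:mmp}
Let $W$ be a smooth, projective, rationally connected variety of dimension at least $2$. Let $\Delta\subset W$ be a smooth prime divisor, and let $0<\epsilon\leq\frac12$ be rational. If $K_W+\epsilon\Delta$ is not pseudoeffective, then $\cg(\Delta)$ is bounded in terms of $\dim W$ and $\epsilon$.
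\end{lemma}

\begin{proof}
We may assume that $\Delta$ is not uniruled. Run the program for $(W,\epsilon\Delta)$, ending in a Mori fiber space $W'\to W''$. Contracted divisors are uniruled \cite{Ka}, so $\Delta$ survives as a divisor $\Delta'\subset W'$.

Every point of $W'$ lies on a rational curve in a fiber. If $\Delta'$ did not dominate $W''$, it would be numerically trivial over $W''$. It would then contain each such curve that it meets, and so be uniruled. Thus $\Delta'$ dominates $W''$.

Log discrepancies do not decrease during the program. Hence a general fiber $G$ is a $\frac12$-log canonical Fano variety, and $-(K_G+\epsilon\Delta'|_G)$ is ample. If $G$ is a curve, then $\Delta'$ has degree less than $2/\epsilon$ over the rationally connected variety $W''$, so $\cg(\Delta)<2/\epsilon$. If $\dim G\geq 2$, then by boundedness $G$ has a projective embedding in which $-K_G$ has bounded degree. So $\Delta'|_G$ has bounded degree, and its linear sections cover it by curves of bounded gonality.
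\end{proof}

The main result of this section is an analogue, for covers, of Sarkisov's rigidity theorem for conic bundles \cite{Sa}. The use of the Hodge index theorem on the divisor $(2g-2)P-\omega$, where $P$ is a section, is classical; see \cite{Sz}.

\begin{proposition}\label{p:odd}
For $m\geq 3$ and $n\geq 1$ there is a constant $c_2(m,n)$ with the following property. Let $E$ be the function field of a rationally connected $m$-fold. Let $L\subset E$ be a subfield of transcendence degree $m-1$ that is algebraically closed in $E$. Let $Q$ be a conic over $L$, and suppose that:
\begin{enumerate}
\item $L(Q)$ embeds in $E$ over $L$, with $e=[E:L(Q)]\leq n$, and
\item $Q$ has nonzero residue along a divisor $\Delta$, on some model of $L$, with $\cg(\Delta)>c_2(m,n)$.
\end{enumerate}
Then $e$ is odd.
\end{proposition}

\begin{proof}
Let $c_2(m,n)$ be the bound of Lemma~\ref{l:mmp} for dimension $m-1$ and $\epsilon=1/(12n)$. Write $E=L(C)$, where $C$ is a smooth, projective, geometrically connected curve over $L$ of genus $g$.

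Suppose that $g=0$. The Brauer class of a conic is the obstruction to descending its geometric line bundle of degree $1$. Pulling back along $C\to Q$ gives $[Q]=e[C]$. Since $[Q]\neq 0$ and $2[C]=0$, the degree $e$ is odd. We now assume that $g\geq 1$ and derive a contradiction.

\para{Step 1: Choice of models}
Fix a smooth projective model $Y_0$ of $E$. Choose a smooth projective model $W$ of $L$ on which $\Delta$ is a smooth divisor. A divisorial valuation of $E$ restricts to a trivial or divisorial valuation of $L$. After blowing up $W$, we may therefore assume that $f\colon Y_0\dashrightarrow W$ maps no divisor into a subset of codimension $2$.

We may write $Q$ as $u^2-av^2=bw^2$, where $b$ is a uniformizer at $\Delta$, and $a$ is a unit at $\Delta$ that is not a square in $\Cb(\Delta)$. Let $\cQ\to W$ be a projective model given by this equation near the generic point of $\Delta$. Let $\cM\to W$ be a projective model of $C$ that restricts to the minimal regular model over $\cO_{W,\Delta}$. Let $Y\to Y_0$ be a resolution of the rational maps from $Y_0$ to $\cQ$ and $\cM$.

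Choose an open set $U\subset W$ that meets $\Delta$ and over which the following hold.
\begin{itemize}
\item The varieties $Y$, $\cM$ and $\cQ$ are nonsingular and flat over $U$, and $\cQ$ is given by the equation above, with $a$ a unit and $b$ an equation of $\Delta$.
\item The class $K_{\cM/U}$ is nef on fibers.
\item The pullbacks of $Y$, $\cM$ and $\cQ$ to any smooth curve germ transverse to $\Delta\cap U$ are nonsingular.
\end{itemize}
The last condition is obtained by applying generic smoothness to a stratification of the preimage of $\Delta$.

\para{Step 2: Restriction to a rational curve}
Let $\ell\colon\Pb^1\to Y_0$ be a general member of a complete family of free rational curves. Then $-K_{Y_0}\cdot\ell\geq 2$. Moreover, $\ell$ avoids any prescribed subset of codimension $2$ and is transverse to any prescribed divisor \cite[II.3]{Ko2}. In particular, $Y\to Y_0$ is an isomorphism along $\ell$. The curve $\bar\ell=f\circ\ell$ is nonconstant because $g\geq 1$. It moves in a family that covers $W$, and it meets $\Delta$ only inside $U$.

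At each point of $\ell$ there are analytic coordinates in which
\[
f(y_1,\ldots,y_m)=(y_1^r,y_2,\ldots,y_{m-1}),
\]
with $\ell$ transverse to $\{y_1=0\}$ if $r>1$. Let $\rho$ be the sum of the numbers $r-1$ over all points of $\Pb^1$. The kernel of $df$ extends to a line subbundle $\cT$ of the tangent bundle of $Y_0$ near $\ell$, and taking determinants gives
\[
\deg\ell^*\cT=-K_{Y_0}\cdot\ell+K_W\cdot\bar\ell+\rho.
\]

Let $S$ be the minimal resolution of the normalization of the main component of $Y\times_W\Pb^1$. Let $P\subset S$ be the section given by $\ell$. In the coordinates above, $P$ lies on a unique branch of the fiber product, and this branch is smooth. Hence the normal bundle of $P$ is $\ell^*\cT$, and
\begin{equation}\label{e:normal}
P^2\geq 2+K_W\cdot\bar\ell+\rho.
\end{equation}
Let $z_1,\ldots,z_s\in\Pb^1$ be the points at which $\bar\ell^*\Delta$ has multiplicity $1$. Any other point of $\bar\ell^*\Delta$ has multiplicity $r\leq 2(r-1)$. Thus
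\begin{equation}\label{e:count}
\Delta\cdot\bar\ell\leq s+2\rho.
\end{equation}

\para{Step 3: Each $z_i$ lowers $P^2$}
We claim that
\begin{equation}\label{e:claim}
-P^2\geq\frac{s}{12n}.
\end{equation}
Let $\omega$ be the pullback to $S$ of the relative dualizing sheaf of its relatively minimal model. It is nef, and $\omega\cdot P\leq-P^2$. Near each $z_i$, the relatively minimal model is the pullback of $\cM$.

Suppose that $g=1$. Then $\cM$ is not smooth over the generic point of $\Delta$. If it were, the valuation of $\Delta$ would have an extension to $E$ of ramification index $1$, with $\Cb(\Delta)$ algebraically closed in the residue field. The residue of $Q$ would survive there, although $Q$ has an $E$-point. So the relatively minimal model has a singular fiber over each $z_i$. It has a section, so each of these fibers has Euler number at least $1$. Noether's formula gives $\omega\cdot P\geq s/12$, and \eqref{e:claim} follows.

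Suppose that $g\geq 2$. Let $\psi\colon S\to\cQ\times_W\Pb^1$ be the natural map, which has degree $e$ onto the main component. The fiber of the target over $z_i$ is a pair of $(-1)$-curves $\Gamma_i,\Gamma_i'$ in its nonsingular locus. The section $\psi(P)$ meets exactly one of them, say $\Gamma_i$. Put $V_i=\psi^*\Gamma_i$. Then $V_i^2=-e$ and $P\cdot V_i=1$.

The components of the fibers of $\cQ$ over $\Delta\cap U$ are parametrized by the double cover obtained by adjoining $\sqrt a$. This cover is irreducible, so $\Gamma_i$ and $\Gamma'_i$ are algebraically equivalent in $\cQ_U$. Pull $K_{\cM/U}$ back to $Y_U$ and push it forward to $\cQ_U$. Proper pushforward commutes with restriction to the transverse curve $\bar\ell$. The resulting class therefore has degrees $\omega\cdot\psi^*\Gamma_i$ and $\omega\cdot\psi^*\Gamma'_i$ on the two components. These degrees are equal, and their sum is $2g-2$. Hence $\omega\cdot V_i=g-1$.

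The class $G=P-\omega/(2g-2)$ has degree $0$ on fibers. It satisfies $G\cdot V_i=\frac12$ and
\[
G^2\geq P^2-\frac{\omega\cdot P}{g-1}\geq 2P^2.
\]
By the Hodge index theorem,
\[
0\geq\Bigl(G+\frac1{2e}\sum_i V_i\Bigr)^2=G^2+\frac s{4e}\geq 2P^2+\frac{s}{4e}.
\]
This proves \eqref{e:claim}.

\para{Step 4: Conclusion}
Combining \eqref{e:normal}, \eqref{e:count} and \eqref{e:claim} gives
\[
\Bigl(K_W+\frac1{12n}\Delta\Bigr)\cdot\bar\ell\leq-2.
\]
The curves $\bar\ell$ cover $W$, so $K_W+\frac1{12n}\Delta$ is not pseudoeffective. The variety $W$ is rationally connected, since $Y_0$ dominates it. Lemma~\ref{l:mmp} now gives $\cg(\Delta)\leq c_2(m,n)$, contrary to the hypothesis.
\end{proof}

\section{Completing the proofs of Theorem~\ref{t:main} and Corollary~\ref{cor:main}}\label{s:proofs}

Let $K=\Cb(x,y)$ be the function field of $\Pb^2$. We construct $X_{m+1}$ as a smooth projective model of a conic over $K_m=\Cb(X_m)$. Each $X_m$ is then rationally connected by \cite{GHS}, and $K_j$ is algebraically closed in $K_m$ for $j\leq m$.

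\begin{proof}[Proof of Theorem~\ref{t:main}]
We argue by induction on $m$.

\para{The case $m=3$}
Choose an even integer $d\geq 6$ with $d>2n$ and $d-1>c_2(3,n)$. Let $F$ be the Fermat curve $\xi^d+\eta^d=1$. It has gonality $d-1$; let $\gamma$ be its genus. Choose an integer $M>d\,c_1(n,\gamma)+2n$, and a polynomial $h\in\mathbb{Q}[t]$ with $h(j^d)=j^2$ for $1\leq j\leq M$. Let $Q$ be the conic over $K$ defined by
\begin{equation}\label{e:conic}
u^2-\bigl(x^2-h(t)\bigr)v^2=\prod_{j=1}^M(t-j^d),\qquad\text{where } t=x^d+y^d,
\end{equation}
and put $K_3=K(Q)$.

Let $Y$ and $L$ be as in the theorem. Then $[L:K]\leq n$, and $L$ is the function field of a rationally connected, hence rational, surface. Let $k=\Cb(T)$ be the algebraic closure of $\Cb(t)$ in $L$. Then $T\cong\Pb^1$ has degree at most $n$ over the $t$-line. Write $L=k(C)$. The curve $C$ has genus at least $\gamma$. A rational surface has no holomorphic $2$-forms, so $H^0(T,\Eb(C)\otimes\cO(-2))=0$. Thus $\mu(C)\leq 1$.

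Let $k'=k(\tau)=\Cb(T')$, where $\tau^d=t$. The functions $\xi=x/\tau$ and $\eta=y/\tau$ define a map $C_{k'}\to F_{k'}$ of degree at most $n$, and $\mu(C_{k'})\leq d$ by \eqref{e:base}. By Theorem~\ref{t:hilbert}, at most $d\,c_1(n,\gamma)$ points of $T'$ are not good. Apart from $0$ and $\infty$, the map from $T'$ to the $t$-line has at most $2n-2$ branch points. We can therefore choose $j$ so that this map is \'etale over $j^d$ and all points over $j^d$ are good.

For each $d$-th root of unity $\zeta$, choose $a_\zeta\in T'$ with $\tau(a_\zeta)=\zeta j$. The right side of \eqref{e:conic} is a uniformizer along the fiber $\cN_{a_\zeta}$. So the residue of $Q$ along this fiber is the pullback of the function
\[
\zeta^2\xi^2-1\in\Cb(F)^\times.
\]
This function has zeros of order $d$ and poles of order $2$ on $F$. It therefore defines a class in $H^1(F,\Zb/2)$.

By Kummer theory, the only nontrivial square class of $\Cb(\xi)$ that becomes trivial in $\Cb(F)$ is that of $1-\xi^d$. Since $d\geq 6$, distinct values of $\zeta^2$ give distinct classes. There are $d/2>n$ of these classes, so one of them lies outside $H(C_{k'})$. Since the corresponding point $a_\zeta$ is good, the residue along its fiber is nonzero.

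Restricting the valuation to $L$, we obtain a divisor $\Delta$ along which $Q_L$ has nonzero residue. The curve $\Delta$ covers the curve $x^d+y^d=j^d$, so its gonality is at least $d-1>c_2(3,n)$. By Proposition~\ref{p:odd}, the degree $[\Cb(Y):L(Q)]$ is odd, as required.

\para{The inductive step}
Suppose that $X_m$ has been constructed, with $m\geq 3$. Let $\Delta\subset X_m$ be a general member of a sufficiently high multiple of a very ample linear system. Then $\Delta$ is smooth and dominates $\Pb^2$. If the canonical bundle of a variety is $p$-very ample, then its covering gonality is at least $p+2$ \cite[Theorem 1.10]{BDELU}. By adjunction we may thus assume that
\[
\cg(\Delta)>\max\{n,\,c_2(m+1,n)\}.
\]
Let $\kappa=\Cb(\Delta)$. We claim that there is an element $a\in\kappa^\times$ that is not a square in $\kappa\otimes_KL$ for any extension $L/K$ of degree at most $n$.

If $m\geq 4$, take $a$ to have a simple zero along a divisor of $\Delta$ that dominates $\Pb^2$. The corresponding valuation is trivial on $K$, so it is unramified in $\kappa\otimes_KL$.

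If $m=3$, then $N=[\kappa:K]$ is finite, and $N\geq\cg(\Delta)>n$. Let $\hat\kappa$ be the Galois closure of $\kappa/K$. A general very ample curve on a model of $\hat\kappa$ has trivial stabilizer in the Galois group. It therefore lies over a valuation of $K$ that splits completely in $\hat\kappa$. Choose $a$ to have order $1$ at one of the $N$ extensions of this valuation to $\kappa$, and order $0$ at the others. Then the $N$ conjugates of $a$ are independent in $\hat\kappa^\times/\hat\kappa^{\times 2}$. If $a$ were a square in $\kappa\otimes_KL$, they would all be squares in $\hat\kappa L$. This would give $2^N\leq n$, which is false. The claim follows.

Lift $a$ to a unit of $\cO_{X_m,\Delta}$, and let $b$ be a uniformizer of this ring. Let $Q$ be the conic $u^2-av^2=b$ over $K_m$, and put $K_{m+1}=K_m(Q)$.

Let $Y$ be a rationally connected cover of $X_{m+1}$ of degree at most $n$. Let $L\subset L'$ be the algebraic closures in $\Cb(Y)$ of $K$ and $K_m$, respectively. Then $L'$ is the function field of a rationally connected cover of $X_m$ of degree at most $n$. By induction, $[L':LK_m]$ is odd.

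The valuation of $\Delta$ is trivial on $K$. It is therefore unramified in $LK_m=L\otimes_KK_m$, with residue algebra $\kappa\otimes_KL$. By the choice of $a$, the conic $Q$ has nonzero residue at one of its extensions to $LK_m$. Since $[L':LK_m]$ is odd, the same is true of one of its extensions to $L'$. The corresponding divisor covers $\Delta$, so its covering gonality exceeds $c_2(m+1,n)$. By Proposition~\ref{p:odd}, the degree $[\Cb(Y):L'(Q)]$ is odd. Hence
\[
[\Cb(Y):LK_{m+1}]=[\Cb(Y):L'(Q)]\cdot[L':LK_m]
\]
is odd.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{t:main} with $2n$ in place of $n$. Take $X=X_m$ and $W=X_{m-1}$.

Suppose that $Y=Y_0\times\Pb^1$ is a rationally connected cover of $X$ of degree at most $n$. Let $L$ be as in the theorem, and let $z$ be the coordinate on $\Pb^1$. At a general point, $Y\dashrightarrow\Pb^2$ is a submersion whose fiber has dimension $m-2\geq 1$. Choose $h\in\Cb(Y_0)$ so that the divisor $\{z=h\}$ passes through this point and is transverse to the fiber. This divisor then dominates $\Pb^2$.

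Let $Y'$ be the double cover of $Y$ with function field $\Cb(Y_0)(\sqrt{z-h})$. It is again birational to $Y_0\times\Pb^1$, so it is rationally connected. It is ramified at a valuation that is trivial on $L$, so it is not obtained from an extension of $L$. Thus $L$ is algebraically closed in $\Cb(Y')$. Now $Y'$ has degree at most $2n$ over $X$, while $[\Cb(Y'):L\cdot\Cb(X)]$ is even. This contradicts Theorem~\ref{t:main} and proves \eqref{i:ruled}.

Statement \eqref{i:uni} follows because $\Pb^m$ is ruled and rationally connected. Statement \eqref{i:multi} follows from \eqref{i:ruled} and Example~\ref{ex:enriques}.
\end{proof}

\end{document}
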